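\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\hf}{h^{\mathrm f}}
\newcommand{\hw}{h^{\mathrm w}}

\begin{document}

\title{First order phase transitions in the entropy rate of\\ Hidden Markov Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The entropy rate of a hidden Markov chain with positive parameters is analytic in the noise, and its Taylor coefficients can be obtained from finite windows. We determine in which dimensions this picture survives, at first order, for hidden Markov fields on $\Z^d$. In the plane, the entropy rate of every stationary Markov field is continuously differentiable in the noise, and finite windows give the derivative with a universal error bound. For identifiable channels the posterior also forgets distant hidden states, which proves the conditional mixing conjecture of Rebeschini and van Handel for stationary fields. In every dimension $d\ge3$ these statements are false. We construct a finitely dependent Markov field whose entropy rate under erasure noise has a corner, and whose posterior has long range memory at that point.
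\end{abstract}

\section{Introduction}

Let $X=\{X_v\}_{v\in\Z^d}$ be a stationary random field over a finite alphabet $\Sigma$. It is a \emph{Markov field of range $r$} if, for every finite set $\La$, the configurations $X_\La$ and $X_{\La^c}$ are conditionally independent given $X_{\partial\La}$. Here $\partial\La$ is the set of sites outside $\La$ within sup-distance $r$ of it. We assume no positivity, mixing or ergodicity. Each site is observed independently through an emission matrix $R$ with a finite output alphabet $\Gamma$, so that $P(Y_v=y\mid X)=R(X_v,y)$. The field $Y$ is a \emph{Hidden Markov Field}.

We call $R$ \emph{$\eta$-noisy} if there is a letter $*\in\Gamma$ with $R(x,*)\ge\eta>0$ for all $x$. Strictly positive matrices and erasure channels are of this kind. A \emph{face} is the set of all emission matrices with a given pattern of zeros. It is \emph{noisy} if one column has no zeros.

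With $\La_n=[-n,n]^d\cap\Z^d$, the entropy rate of $Y$ is
\begin{equation}
\bar H(R)=\lim_{n\to\infty}\frac{H(Y_{\La_n})}{|\La_n|}.
\end{equation}
Logarithms are natural. An expression such as $P(Y_v\mid Y_A)$ is evaluated at the realized values, and $Y_{\setminus v}$ denotes all observations except $Y_v$.

For $d=1$ the study of $\bar H$ goes back to Blackwell \cite{Blackwell} and Birch \cite{Birch}. Zuk, Domany, Kanter and Aizenman \cite{ZDKA} showed that in two regimes each Taylor coefficient of $\bar H$ is determined by a finite window, and asked about the domain of analyticity. Han and Marcus \cite{HM} proved analyticity for positive parameters. See \cite{TD,Travers} for later work on analyticity and on the convergence of finite windows. These results rest on the fact that a chain, conditioned on its observations, forgets distant states.

For $d\ge2$ the hidden field may have phase transitions of its own. We therefore fix the law of $X$ and ask whether the noise alone can produce a singularity. A corner of $\bar H$, that is, a first order transition, is familiar for codes on sparse random graphs, where optimal decoding breaks down abruptly \cite{MMU}. On lattices, a transition of this type was predicted by nonrigorous arguments for randomly pinned glasses \cite{CB}. The general rigorous method, an integration over the noise level, applies only to almost every noise level \cite{EM}, and so cannot decide the question.

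Rebeschini and van Handel \cite{RvH} studied the corresponding forgetting property. The model is \emph{conditionally mixing} if, for every finite set $A$,
\begin{equation}\label{cm}
\E\,\big\|P(X_A=\cdot\mid Y,X_{\La_n^c})-P(X_A=\cdot\mid Y)\big\|_1\longrightarrow0\qquad(n\to\infty).
\end{equation}
They showed that this can fail in the plane when only products of neighbouring spins are observed, and they proved it for monotone mixing fields. They conjectured it for mixing binary fields on $\Z^2$ whose spins are observed individually through a binary symmetric channel.

Here we show that the critical dimension for both questions is two. In the plane, $\bar H$ is continuously differentiable on every noisy face, and (\ref{cm}) holds whenever $R$ is noisy and has linearly independent rows. For $d\ge3$ both conclusions fail, even for a finitely dependent field. To our knowledge this is the first proof of a first order transition, driven by the observation noise, in a stationary lattice model with finite alphabet and finite range.

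The same critical dimension occurs in the random field Ising model, to which hidden Markov chains were related in \cite{ZKD}. Our planar argument adapts the fluctuation argument of Imry and Ma \cite{IM} and of Aizenman and Wehr \cite{AW}; quantitative versions with doubly logarithmic rates appear in \cite{Chatterjee,DHP}. Those works concern independent disorder, whereas the observations $Y_v$ are dependent. For $d\ge3$, order in the random field Ising model was proved in \cite{Imbrie,BK}. We borrow the idea of Ding and Zhuang \cite{DZ} of applying the Peierls map to the disorder, and the coarse graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}.

Section \ref{sec:main} states and proves the two main theorems. Section \ref{sec:coef} computes the first order coefficient of $\bar H$ from finite windows. Section \ref{sec:dom} combines these results to describe the domain of differentiability. We close with some open problems.

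\section{From finite windows to the infinite field}\label{sec:main}

For a finite set $\La$ and $v\in\La$, put
\[
\alpha_v^\La=P(Y_v\mid Y_{\La\setminus v},X_{\partial\La}),\qquad
\beta_v^\La=P(Y_v\mid Y_{\La\setminus v}),\qquad
Z_v^\La=\log(\alpha_v^\La/\beta_v^\La).
\]
The Markov property and the independence of the emissions give
\begin{equation}\label{block}
\alpha_v^\La=P(Y_v\mid Y_{\setminus v},X_{\La^c}).
\end{equation}
Thus enlarging $\La$ adds conditioning in $\beta_v^\La$ and removes conditioning in $\alpha_v^\La$. Moreover, every $\alpha_v^\La$ conditions on more than every $\beta_v^{\La'}$. Define the free and wired entropies, and their gap, by
\[
\hf_n=-\E\log\beta_0^{\La_n},\qquad \hw_n=-\E\log\alpha_0^{\La_n},\qquad g_n=\hf_n-\hw_n=\E Z_0^{\La_n}.
\]
These are two-sided versions of Birch's bounds. The sequence $\hf_n$ decreases and $\hw_n$ increases, and they enclose the erasure entropy $H(Y_0\mid Y_{\setminus0})$ of \cite{VW}. In particular, $g_n$ decreases and $0\le g_n\le\log|\Gamma|$.

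A \emph{direction} at $R$ is a matrix $T$ with zero row sums which vanishes wherever $R$ does. We write $\tau_v=T(X_v,Y_v)/R(X_v,Y_v)$, so that
\begin{equation}\label{mean0}
\E[\tau_v\mid X,Y_{\setminus v}]=0.
\end{equation}
Replacing $R$ by $R+tT$ at the sites of $\La$ multiplies the joint law of $(X,Y)$ by $\prod_{v\in\La}(1+t\tau_v)$.

\subsection{The Planar Regime}

\begin{theorem}\label{thm:plane}
Let $X$ be a stationary Markov field of range $r$ on $\Z^2$, and let $R$ be $\eta$-noisy.
\begin{enumerate}
\item There is a constant $C$, depending only on $r,|\Sigma|,|\Gamma|$ and $\eta$, such that
\begin{equation}
g_n\le\frac{C}{\sqrt{\log\log n}}\qquad(n\ge3).
\end{equation}
\item If the rows of $R$ are linearly independent, then the model is conditionally mixing. The left side of (\ref{cm}) is $O((\log\log n)^{-1/4})$.
\end{enumerate}
\end{theorem}

The proof uses two ideas. First, the boundary of a box of side $L$ holds only $O(L)$ nats, which bounds what the observations can say about it. Second, a change of order $K/L$ in the noise is absorbed by the natural fluctuations of $L^2$ observations, for any fixed $K$. If the gap stayed positive, such a change would increase the information about the boundary by an amount of order $KL$. For large $K$ this is impossible.

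In this subsection $C$ denotes constants that depend only on $r,|\Sigma|,|\Gamma|$ and $\eta$. The first two lemmas hold in every dimension.

\begin{lemma}\label{lem:dens}
Let $U$ be a random variable with values in $\Gamma$, and let $\mathcal F\subset\mathcal F'$ be $\sigma$-fields. Put $p=P(U\mid\mathcal F)$, $p'=P(U\mid\mathcal F')$ and $\kappa=H(U\mid\mathcal F)-H(U\mid\mathcal F')$. Then, with $C$ depending only on $|\Gamma|$,
\[
\|\log p\|_4\le C,\qquad \|\log(p'/p)\|_1\le C\kappa^{1/2},\qquad \|\log(p'/p)\|_2\le C\kappa^{1/6}.
\]
\end{lemma}

\begin{IEEEproof}
The first bound holds because $t|\log t|^4$ is bounded on $[0,1]$, and it applies to $p'$ as well. Let $Z=\log(p'/p)$, so that $\E Z=\kappa$. The inequality $b\log(a/b)\le a-b$ shows that the mean of the negative part of $Z$ is at most the mean total variation distance between the two conditional laws of $U$. By Pinsker's inequality this is at most $\sqrt{\kappa/2}$. Hence $\|Z\|_1\le\kappa+\sqrt{2\kappa}\le C\sqrt\kappa$. Finally, $\|Z\|_2\le\|Z\|_1^{1/3}\|Z\|_4^{2/3}$.
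\end{IEEEproof}

Let $E_*$ be the channel that always emits $*$. For the rest of this subsection we use the direction $T=R-E_*$, which reduces the noise. For this direction
\[
\tau_v=1-\frac{\mathbf 1\{Y_v=*\}}{R(X_v,*)},\qquad |\tau_v|\le\frac1\eta .
\]
The next lemma provides the sign that replaces any monotonicity assumption on the field.

\begin{lemma}\label{lem:pos}
For $v\in\La$ we have $\E[\tau_vZ_v^\La]\ge\E Z_v^\La$.
\end{lemma}

\begin{IEEEproof}
Let $\alpha_*=P(Y_v=*\mid Y_{\La\setminus v},X_{\partial\La})$ and $\beta_*=P(Y_v=*\mid Y_{\La\setminus v})$. Averaging over $Y_v$ given $(X,Y_{\setminus v})$, we get
\[
\E[\tau_vZ_v^\La]=\E Z_v^\La-\E\log(\alpha_*/\beta_*).
\]
Since $\E[\alpha_*\mid Y_{\La\setminus v}]=\beta_*$, Jensen's inequality gives $\E\log(\alpha_*/\beta_*)\le0$.
\end{IEEEproof}

We now compare two scales.

\begin{lemma}\label{lem:two}
Let $d=2$. For integers $1\le\ell\le L$ and real $0<K\le\eta L$,
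\begin{equation}\label{two}
g_\ell\le\frac CK+Ce^{CK^2}\Big((g_\ell-g_{2L})^{1/6}+\frac\ell L\Big).
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $\La=\La_L$. For $0\le t\le K/L$ define
\[
\Phi=\log\frac{P(X_{\partial\La}\mid Y_\La)}{P(X_{\partial\La})}=\log\frac{P(Y_\La\mid X_{\partial\La})}{P(Y_\La)},\qquad
\phi(t)=\E\Big[\Phi\prod_{u\in\La}(1+t\tau_u)\Big].
\]
The function $\Phi$ is always computed with the original matrix $R$. The product is nonnegative and has conditional mean one given $X$. Since $\Phi\le-\log P(X_{\partial\La})$, and $\phi(0)$ is a mutual information,
\begin{equation}\label{area}
\phi(t)-\phi(0)\le H(X_{\partial\La})\le CL .
\end{equation}

The difference $\Phi-Z_v^\La$ does not depend on $Y_v$. By (\ref{mean0}),
\begin{equation}\label{phiprime}
\phi'(t)=\sum_{v\in\La}\E\big[\tau_vZ_v^\La\rho_v^\La\big],\qquad\text{where}\quad \rho_v^W=\prod_{u\in W\setminus v}(1+t\tau_u).
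\end{equation}
The $\tau_u$ are independent and centered given $X$. Hence
\begin{equation}\label{rho}
\E\rho_v^W=1,\qquad \E(\rho_v^W)^2\le\exp(t^2|W|/\eta^2).
\end{equation}
In particular $\|\rho_v^\La\|_2\le e^{CK^2}$. By Lemma \ref{lem:dens}, each term of (\ref{phiprime}) is at most $Ce^{CK^2}$ in absolute value.

Suppose that $W=v+\La_\ell$ is contained in $\La$. This holds for all but a fraction $C\ell/L$ of the sites $v$. Then $W\subset\La\subset v+\La_{2L}$, and both $\hf_\ell-\hf_{2L}$ and $\hw_{2L}-\hw_\ell$ are at most $g_\ell-g_{2L}$. Apply Lemma \ref{lem:dens} to the pair $\beta_v^W,\beta_v^\La$ and, using (\ref{block}), to the pair $\alpha_v^\La,\alpha_v^W$. This gives
\[
\|Z_v^\La-Z_v^W\|_2\le C(g_\ell-g_{2L})^{1/6}.
\]
Thus replacing $Z_v^\La$ by $Z_v^W$ in (\ref{phiprime}) changes the term by at most $Ce^{CK^2}(g_\ell-g_{2L})^{1/6}$.

After this replacement the factors with $u\notin W$ average to one, and the term equals $\E[\tau_vZ_v^W\rho_v^W]$. By (\ref{rho}), $\|\rho_v^W-1\|_2\le Ce^{CK^2}\ell/L$. By Lemma \ref{lem:pos}, $\E[\tau_vZ_v^W]\ge g_\ell$. Summing over $v$,
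\[
\phi'(t)\ge|\La|\Big[g_\ell-Ce^{CK^2}\Big((g_\ell-g_{2L})^{1/6}+\frac\ell L\Big)\Big].
\]
Integrate over $0\le t\le K/L$ and compare with (\ref{area}). Since $|\La|\ge L^2$, we obtain (\ref{two}).
\end{IEEEproof}

\begin{IEEEproof}[Proof of Thm. \ref{thm:plane}]
1) We may assume that $n$ is large. Let $m$ be the largest even integer with $m^m\le n$, so that $\log m\ge\frac12\log\log n$. Among the scales $\ell=m^j$, $0\le j<m$, there is one with $g_\ell-g_{m\ell}\le(\log|\Gamma|)/m$. Apply Lemma \ref{lem:two} with $L=m\ell/2$ and $K=c\sqrt{\log m}$, where $c>0$ is small enough that $e^{CK^2}\le m^{1/12}$. We get
\[
g_n\le g_\ell\le C(\log m)^{-1/2}+Cm^{-1/12}.
\]

2) First let $A=\{0\}$. Let $\xi$ and $\xi'$ be the conditional laws of $X_0$ given $Y_{\setminus0}$ and given $(Y_{\setminus0},X_{\La_n^c})$, written as row vectors. The corresponding laws of $Y_0$ are $\xi R$ and $\xi'R$. Pinsker's inequality gives $\E\|\xi'R-\xi R\|_1\le\sqrt{2g_n}$. The rows of $R$ are independent, so $\E\|\xi'-\xi\|_1=O(\sqrt{g_n})$.

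It remains to condition on $Y_0$. Any two joint laws $\mu,\mu'$ of a pair $(x,y)$ satisfy
\[
\sum_y\mu'(y)\,\|\mu'(\cdot\mid y)-\mu(\cdot\mid y)\|_1\le2\|\mu'-\mu\|_1 .
\]
Applied to $\xi(x)R(x,y)$ and $\xi'(x)R(x,y)$, this bounds the left side of (\ref{cm}) by $2\E\|\xi'-\xi\|_1$.

For $A\subset\La_k$, group the sites into the translates of $\La_k$ by $(2k+1)\Z^2$. The grouped field is again a stationary Markov field. Its emission matrix is a tensor power of $R$, which is noisy and has independent rows. The single site case now applies, and intermediate values of $n$ are covered because the left side of (\ref{cm}) decreases in $n$.
\end{IEEEproof}

\subsection{The Regime of Three or More Dimensions}

In this subsection we write $u\sim v$ when $\|u-v\|_1\le1$, including the case $u=v$. For a set $A$ we put $A^+=\{u:u\sim v\text{ for some }v\in A\}$, and we abbreviate $\{u\}^+$ to $u^+$.

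Fix a finite field $\F_q$ and an integer $N$. Choose, independently and uniformly, a vector $s_v\in\F_q^N$ for every site, and a matrix $G_{uv}\in\F_q^{N\times N}$ for every ordered pair $u\sim v$. Put
\begin{equation}\label{eqs}
z_u=\sum_{v\sim u}G_{uv}s_v .
\end{equation}
The letter $X_u$ has $2N$ components. The first $N$ are the \emph{data symbols}, the entries of $s_u$. The other $N$ are the \emph{equations}. The $i$-th equation consists of the $i$-th rows of the matrices $G_{uv}$, $v\sim u$, together with the $i$-th entry of $z_u$. The channel $R_\eps$ erases each of the $2N$ components independently with probability $\eps$.

The field $X$ is stationary, and its restrictions to sets at distance greater than two are independent. It is also a Markov field of range two: given $X_{\La^c}$, the configuration $X_\La$ is uniform among those that satisfy (\ref{eqs}) for $u\in\La^+$. For $0<\eps<1$ the matrices $R_\eps$ lie in a single noisy face and have linearly independent rows.

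\begin{theorem}\label{thm:three}
Let $d\ge3$ and $q\ge2^{16(2d+1)}$. For all sufficiently large $N$,
\begin{equation}\label{corner}
\bar H(R_{1/2+t})+\bar H(R_{1/2-t})\le2\bar H(R_{1/2})-tN\log q\qquad(0\le t\le\tfrac14).
\end{equation}
In particular, $\eps\mapsto\bar H(R_\eps)$ is not differentiable at $\eps=\frac12$.
\end{theorem}

The model is a spatially coupled code in the spirit of \cite{KRU}, but with the block size and the coupling range kept fixed. Its entropy is the rank of a random matrix, and transposing the matrix exchanges $\eps$ with $1-\eps$. We shall see that transposing it only inside an undecodable region lowers the rank in proportion to the surface of that region. For $d\ge3$, random fluctuations are too small to account for such a change.

Let $I_v\subset\{1,\dots,N\}$ index the erased data symbols at $v$, and let $J_u$ index the surviving equations at $u$. Put $\omega=(I,J,G)$ and
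\[
a(A)=\sum_{v\in A}|I_v|,\qquad b(A)=\sum_{u\in A}|J_u| .
\]
Let $M=M(\omega)$ be the matrix with rows $(u,i)$, $i\in J_u$, and columns $(v,j)$, $j\in I_v$. Its entries are $G_{uv}(i,j)$ if $u\sim v$, and zero otherwise. We write $M[U,V]$ for the submatrix with rows at the sites of $U$ and columns at the sites of $V$, and we put $M[V]=M[V^+,V]$. Below, $C$ and $c$ are positive constants that depend only on $d$.

\begin{lemma}\label{lem:rank}
The limit $f(\eps)=\lim_n\E\rk M[\La_n]/|\La_n|$ exists and satisfies $f(\eps)=f(1-\eps)$. With $H_b$ the binary entropy function,
\begin{equation}\label{Hrank}
\bar H(R_\eps)=2NH_b(\eps)+(1-\eps)\big(N+(2d+1)N^2\big)\log q+f(\eps)\log q .
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $\La=\La_n$. The erasure pattern, the surviving data and the surviving coefficients in $Y_\La$ contribute the first two terms. Condition on them and on the data in $\La^+\setminus\La$. The surviving entries of $z_\La$ are then uniform on a coset of the column space of $M[\La,\La]$. The extra conditioning changes the entropy by $O(n^{d-1})$, and the ranks of $M[\La,\La]$ and $M[\La]$ differ by $O(n^{d-1})$. This proves (\ref{Hrank}) and the existence of $f$. Finally, transposition maps the law of $M[\La,\La]$ at $\eps$ to its law at $1-\eps$.
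\end{IEEEproof}

For a box $\La$, let $S=S_\La$ be the set of sites at which some vector of $\ker M[\La]$ is nonzero. These are the sites whose data cannot be decoded even when all data outside $\La$ are revealed. For a finite set $A$, define its interior and boundary by
\[
A^\circ=\{u:u^+\subset A\},\qquad B(A)=A^+\setminus A^\circ .
\]
Let $\mathcal C_n$ be the family of finite sets $A\ni0$ for which $B(A)$ has $n$ sites and is connected by steps of $\ell^1$-length at most two.

\begin{lemma}\label{lem:contour}
If $0\in S$, then there is a set $A\in\bigcup_n\mathcal C_n$, $A\subset\La$, such that:
\begin{enumerate}
\item $u^+\cap A\cap S\neq\emptyset$ for every $u\in B(A)$;
\item $S$ does not meet $A^{++}\setminus A$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Let $\mathcal G$ be the bipartite graph with one row vertex and one column vertex at each site, in which row $u$ is joined to column $v$ when $u\sim v$. Consider the subgraph induced by the columns of $S$ and the rows of $S^+$, and let $W$ be its component containing column $0$. Let $\mathcal O$ be the infinite component of $\mathcal G\setminus W$, and let $A$ be the set of sites whose column is not in $\mathcal O$. A column outside the box $\La$ escapes to infinity along an outward straight line that avoids $W$. So $0\in A\subset\La$.

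Let $\Pi$ be the set of edges between $\mathcal O$ and its complement. Every edge of $\Pi$ has an endpoint in $W$. This endpoint is a row, since all neighbours of a column of $W$ lie in $W$. The row is adjacent to a column of $W$, whose site is in $A\cap S$. The other endpoint of the edge is a column outside $S$, since otherwise it would belong to $W$.

It follows that no row of $A^+$ lies in $\mathcal O$, and that $\Pi$ consists exactly of the edges from rows of $A^+$ to columns outside $A$. The row endpoints of $\Pi$ thus form $B(A)$, and the column endpoints form $A^{++}\setminus A$. This proves 1) and 2).

For the connectivity of $B(A)$ we use the argument of \cite{Timar}. The graph $\mathcal G$ is isomorphic to the grid $\Z^d\times\{0,1\}$, so its cycles are generated mod $2$ by squares. Suppose that $\Pi$ splits into nonempty parts $\Pi_1,\Pi_2$ with no square meeting both. Then every square, and hence every cycle, contains an even number of edges of $\Pi_1$. But both sides of $\Pi$ are connected, so some cycle contains exactly one edge of each part. This is a contradiction. As two rows on a square are within distance two, $B(A)$ is connected as required.
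\end{IEEEproof}

For any finite set $A$, let $\Theta_A\omega$ be obtained from $\omega$ by exchanging $I_v$ and $J_v$ for $v\in A$, and replacing $G_{uv}$ by the transpose of $G_{vu}$ whenever $u,v\in A$. At $\eps=\frac12$ this map preserves the law of $\omega$. For the fixed box $\La$, put
\[
F(\omega)=\rk M(\omega)[\La],\qquad \Delta_A=F(\omega)-F(\Theta_A\omega).
\]
Next, build $M[A]$ from $M[A^\circ,A]$ by adding the rows at the sites of $B(A)$ one at a time, in a fixed order. Call a row at $u$ \emph{wasted} if it does not increase the rank, although the kernel just before its addition contains a vector that is nonzero on $u^+\cap A$. Let $w(A)$ be the number of wasted rows.

\begin{lemma}\label{lem:flip}
The set $A$ of Lemma \ref{lem:contour} satisfies $\Delta_A\ge b(A^+\setminus A)-w(A)$.
\end{lemma}

\begin{IEEEproof}
Let $O=\La\setminus A^{++}$ and $D=\La\setminus(A\cup O)$. All vectors of $\ker M[\La]$ vanish on $D$, and no row involves columns from both $A$ and $O$. Hence $\ker M[\La]=\ker M[A]\oplus\ker M[O]$, and
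\[
F(\omega)=\rk M[A]+a(D)+\rk M[O].
\]
For every $u\in B(A)$, the space $\ker M[A]$ contains a vector that is nonzero on $u^+\cap A$. The same then holds for each of the larger kernels met while building $M[A]$. Thus every added row either increases the rank or is wasted, and
\begin{equation}\label{before}
F(\omega)=\rk M[A^\circ,A]+b(B(A))-w(A)+a(D)+\rk M[O].
\end{equation}

Now split the columns of $M(\Theta_A\omega)[\La]$ into four groups. Those at $A^\circ$ involve only rows in $A$, and form the transpose of $M[A^\circ,A]$. There are $b(A\setminus A^\circ)$ columns at $A\setminus A^\circ$, and $a(D)$ columns at $D$. Those at $O$ form the unchanged matrix $M[O]$. Therefore
\begin{equation}\label{after}
F(\Theta_A\omega)\le\rk M[A^\circ,A]+b(A\setminus A^\circ)+a(D)+\rk M[O].
\end{equation}
Subtract (\ref{after}) from (\ref{before}), and note that $B(A)$ is the disjoint union of $A\setminus A^\circ$ and $A^+\setminus A$.
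\end{IEEEproof}

The following lemma is the only place where $d\ge3$ is needed. We put $\delta=1/(8(2d+1))$.

\begin{lemma}\label{lem:chain}
We have $|\mathcal C_n|\le e^{Cn}$. At $\eps=\frac12$, the probability that $\Delta_A\ge\delta Nn$ for some $n$ and some $A\in\mathcal C_n$ tends to zero as $N\to\infty$, uniformly in $\La$ and $q$.
\end{lemma}

\begin{IEEEproof}
\emph{Increments.} Let $A,A'$ be finite sets. The configurations $\Theta_A\omega$ and $\Theta_{A'}\omega$ have the same product law. They agree at all sites outside $A\triangle A'$, and on all blocks $G_{uv}$ with $u,v\notin A\triangle A'$. Given this common part, $F(\Theta_A\omega)$ and $F(\Theta_{A'}\omega)$ therefore have the same mean. Each is a function of at most $(4d+3)N|A\triangle A'|$ remaining independent variables, namely erasure indicators and rows of blocks. Changing one variable changes the rank by at most one. The bounded differences inequality \cite{McD} gives
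\begin{equation}\label{incr}
P\big(|\Delta_A-\Delta_{A'}|\ge t\big)\le4\exp\Big(-\frac{ct^2}{N|A\triangle A'|}\Big).
\end{equation}

\emph{Coarse graining.} Let $Q$ be a box with sides at most $2\ell$, and let $e_Q$ count the lattice edges in $Q$ between $A$ and its complement. Then
\begin{equation}\label{iso}
\min\big(|Q\cap A|,|Q\setminus A|\big)\le4\ell\,e_Q .
\end{equation}
Indeed, join each point of $Q\cap A$ to each point of $Q\setminus A$ by correcting the coordinates one at a time. Every such path uses one of the $e_Q$ edges, and each edge is used at most $2\ell|Q|$ times.

For $A\in\mathcal C_n$, let $A_k$ be the union of those cubes of the grid of side $2^k$ that are at least half filled by $A$. Thus $A_0=A$. At most $2dn$ edges leave $A$, so (\ref{iso}) gives $|A\triangle A_k|\le C2^kn$. Hence
\begin{equation}\label{sym}
|A_k\triangle A_{k+1}|\le C2^kn .
\end{equation}
A boundary face of $A_k$ separates two adjacent cubes. By (\ref{iso}), their union contains at least $c2^{k(d-1)}$ edges leaving $A$. So $A_k$ has at most $m_k=Cn2^{-k(d-1)}$ boundary faces, and it is empty if $m_k<1$.

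Let $m_k\ge1$. The set $A_k$ is determined by its boundary faces, and each face has a point of $B(A)$ in one of its two cubes. Traversing a spanning tree of $B(A)$ gives a tour of length at most $4n$. List the faces in the order of this tour. The set $B(A)$ has diameter at most $2n$ and meets both halves of a coordinate axis, so there are at most $(Cn)^d$ choices for the first face. In units of $2^k$, the displacements between successive faces have total length at most
\[
4n2^{-k}+Cm_k\le C2^{k(d-2)}m_k .
\]
The number of sequences of $m$ integers whose absolute values sum to at most $\sigma$ is at most $2^m\binom{\sigma+m}{m}$. Allowing also for the orientations of the faces, we find
\begin{equation}\label{count}
\log\big|\{A_k:A\in\mathcal C_n\}\big|\le C\log(2n)+C(k+1)\,n\,2^{-k(d-1)} .
\end{equation}
The case $k=0$ gives $|\mathcal C_n|\le e^{Cn}$.

\emph{Chaining.} Since $\Delta_\emptyset=0$, we have $\Delta_A=\sum_k(\Delta_{A_k}-\Delta_{A_{k+1}})$, where only the levels with $m_k\ge1$ contribute. As $d\ge3$, these levels satisfy $2^k\le C\sqrt n$, and so $n2^{-3k/2}\ge cn^{1/4}$. If $\Delta_A\ge\delta Nn$, then for some $k$ the $k$-th term is at least $t_k=\frac18\delta Nn2^{-k/4}$, because $\sum_k2^{-k/4}<8$.

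For a given pair $(A_k,A_{k+1})$ this has probability at most $4\exp(-cNn2^{-3k/2})$, by (\ref{incr}) and (\ref{sym}). By (\ref{count}) and $d\ge3$, the number of pairs is at most $\exp(Cn2^{-3k/2})$. For large $N$ the total probability is therefore at most
\[
\sum_{n\ge1}C\log(2n)\exp(-cNn^{1/4}),
\]
which tends to zero as $N\to\infty$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Thm. \ref{thm:three}]
Let $p_N$ be the supremum of $P(v\in S_\La)$ at $\eps=\frac12$, over all boxes $\La$ and all sites $v$. We first show that $p_N\to0$. By stationarity we may take $v=0$.

Fix $A\in\mathcal C_n$. Every site of $A\setminus A^\circ$ has a neighbour in $A^+\setminus A$, so $|A^+\setminus A|\ge n/(2d+1)=8\delta n$. Hoeffding's inequality gives
\[
P\big(b(A^+\setminus A)\le2\delta Nn\big)\le e^{-\delta Nn}.
\]
Given the erasure pattern and the earlier rows, a new row at $u$ has independent uniform entries in the columns at $u^+\cap A$. It annihilates a given vector that is nonzero there with probability $1/q$. So it is wasted with conditional probability at most $1/q$. At most $Nn$ rows are added and $q^\delta\ge4$, whence
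\[
P\big(w(A)\ge\delta Nn\big)\le2^{Nn}q^{-\delta Nn}\le2^{-Nn}.
\]
Since $|\mathcal C_n|\le e^{Cn}$, the probability that either event occurs for some $n$ and some $A\in\mathcal C_n$ tends to zero as $N\to\infty$. If neither occurs and $0\in S_\La$, then Lemmas \ref{lem:contour} and \ref{lem:flip} give a set $A\in\mathcal C_n$ with $\Delta_A\ge\delta Nn$. Lemma \ref{lem:chain} now shows that $p_N\to0$.

Next consider the expected nullity
\[
\E\dim\ker M[\La]=N\eps|\La|-\E\rk M[\La].
\]
Its derivative in $\eps$ is a sum over the components at the sites $u\in\La^+$. Each term is the probability that erasing that component increases the nullity, necessarily by one. This event does not depend on the state of the component. If it occurs and the component is erased, then $S_\La$ meets $u^+$. Moreover, $S_\La$ can only grow as more components are erased. For $\frac14\le\eps\le\frac12$, each term is thus at most $(2d+1)p_N/\eps\le4(2d+1)p_N$.

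Put $\theta=8(2d+1)p_N$. The derivative of the expected nullity is then at most $\theta N|\La^+|$. Integrating, letting $\La$ grow, and using the symmetry of $f$, we get
\begin{equation}\label{cusp}
f(\tfrac12\pm t)\le f(\tfrac12)-(1-\theta)Nt\qquad(0\le t\le\tfrac14).
\end{equation}
Take $N$ so large that $\theta\le\frac12$. The first two terms of (\ref{Hrank}) are concave in $\eps$, so (\ref{corner}) follows.
\end{IEEEproof}

The nullity per site, $N\eps-f(\eps)$, always has slope between $0$ and $2N$. By (\ref{cusp}), its difference quotients at $\frac12$ are at most $\theta N$ on the left and at least $(2-\theta)N$ on the right. For large $N$ the jump is therefore almost the largest possible.

\section{Computation of the first order coefficient}\label{sec:coef}

We return to a general stationary Markov field, in any dimension. For a direction $T$ at $R$, define
\begin{equation}
\Psi_\ell(R,T)=-\E\big[\tau_0\log P(Y_0\mid Y_{\La_\ell\setminus0})\big].
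\end{equation}
This is a finite sum that involves only the law of $X_{\La_\ell}$. Like $g_\ell$, it is continuous in $R$ within a face. Derivative formulas of this type are known for $d=1$; see \cite{Pfister}. The gap $g_\ell$ controls their error.

\begin{proposition}\label{prop:coef}
Suppose that $|T(x,y)|\le\lambda R(x,y)$ for all $x,y$. For $1\le\ell\le L$, the derivative of $H(Y_{\La_L})$ with respect to the emission matrix, in the direction $T$, satisfies
\begin{equation}\label{coef}
\Big|\frac{\partial_TH(Y_{\La_L})}{|\La_L|}-\Psi_\ell(R,T)\Big|\le C\lambda\Big(\sqrt{g_\ell}+\frac\ell L\Big),
\end{equation}
where $C$ depends only on $d$ and $|\Gamma|$.
\end{proposition}

\begin{IEEEproof}
Let $\La=\La_L$. Differentiating the density $\prod_v(1+t\tau_v)$ and using (\ref{mean0}), we get
\[
\partial_TH(Y_\La)=-\sum_{v\in\La}\E[\tau_v\log P(Y_\La)]=-\sum_{v\in\La}\E[\tau_v\log\beta_v^\La].
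\]
If $W=v+\La_\ell\subset\La$, then $\E\log(\beta_v^\La/\beta_v^W)\le\hf_\ell-\hw_\ell=g_\ell$. By Lemma \ref{lem:dens}, the term at $v$ is within $C\lambda\sqrt{g_\ell}$ of $\Psi_\ell$. The other sites form a fraction at most $C\ell/L$ of $\La$, and their terms, like $\Psi_\ell$, are bounded by $C\lambda$.
\end{IEEEproof}

\section{Domain of differentiability}\label{sec:dom}

We can now compare the two regimes.

\begin{theorem}\label{thm:dom}
\begin{enumerate}
\item For every stationary Markov field on $\Z^2$, the function $\bar H$ is continuously differentiable on every noisy face. If $R$ is $\eta$-noisy and $|T|\le\lambda R$, then
\[
|\partial_T\bar H(R)-\Psi_\ell(R,T)|\le C\lambda(\log\log\ell)^{-1/4}\qquad(\ell\ge3),
\]
where $C$ depends only on $r,|\Sigma|,|\Gamma|$ and $\eta$.
\item In any dimension, if $g_n\to0$ at $R$, then $\bar H$ is differentiable at $R$ along every smooth curve in its face.
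\item The model of Thm. \ref{thm:three} at $\eps=\frac12$ has $\lim_ng_n>0$, and it is not conditionally mixing.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
1) By Thm. \ref{thm:plane}, $g_\ell\to0$ uniformly on compact subsets of a noisy face. By (\ref{coef}), the gradients of the smooth functions $H(Y_{\La_L})/|\La_L|$ then form a uniformly Cauchy sequence on such subsets. Hence $\bar H$ is continuously differentiable, and the error bound follows on letting $L\to\infty$ in (\ref{coef}).

2) Let $t\mapsto R(t)$ be the curve, with $R(0)=R$. Integrate (\ref{coef}) along it, let $L\to\infty$, and use the continuity of $g_\ell$ and $\Psi_\ell$. All limit points of $(\bar H(R(t))-\bar H(R))/t$ as $t\to0$ lie within $O(\sqrt{g_\ell(R)})$ of $\Psi_\ell(R,R'(0))$. Since $\ell$ is arbitrary, these limit points coincide.

3) By part 2) and Thm. \ref{thm:three}, $g_n$ does not tend to zero. The event that all components at the origin are erased has positive probability and is independent of $(X,Y_{\setminus0})$. If (\ref{cm}) held for $A=\{0\}$, then restricting to this event would give
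\[
\E\big\|P(X_0=\cdot\mid Y_{\setminus0},X_{\La_n^c})-P(X_0=\cdot\mid Y_{\setminus0})\big\|_1\to0 .
\]
This would imply $\hw_n\to H(Y_0\mid Y_{\setminus0})=\lim_n\hf_n$, a contradiction.
\end{IEEEproof}

Theorem \ref{thm:three} exhibits one singular noise level. The standard area argument \cite{MMU,EM} shows that along the following lines such levels must be exceptional, whatever the dimension.

\begin{proposition}
For any $d$ and any emission matrix $R$, the gap $g_n$ tends to zero at $R(t)=(1-t)R+tE_*$ for almost every $t\in(0,1)$.
\end{proposition}

\begin{IEEEproof}
Let $g_\infty(t)$ be the limit of the gap at $R(t)$, and let $\La=\La_L$. We have $R'(t)=-(R(t)-E_*)/(1-t)$. Differentiate the mutual information as in Prop. \ref{prop:coef}, with $\tau_v$ belonging to the direction $R(t)-E_*$. By Lemma \ref{lem:pos},
\[
-\frac{d}{dt}I(X_{\partial\La};Y_\La)=\frac1{1-t}\sum_{v\in\La}\E[\tau_vZ_v^\La]\ge|\La|\,g_\infty(t).
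\]
Hence $\int_0^1g_\infty(t)\,dt\le H(X_{\partial\La})/|\La|$, which tends to zero as $L\to\infty$.
\end{IEEEproof}

\section{Conclusion}

The link between finite windows and the entropy rate extends, at first order, from chains to all stationary planar Markov fields. In the plane, noise never creates a corner in $\bar H$, and an identifiable noisy channel never creates long range memory in the posterior. From dimension three on, it can create both, even when the hidden field is finitely dependent.

Several questions remain open. Our example has hard constraints and erasure noise, and its proof uses an exact duality. We have not obtained a corner for a field with strictly positive conditional probabilities observed through a strictly positive channel. In the plane we have treated only stationary fields and only the first derivative. We do not know the best universal rate of decay of $g_n$, or which higher order singularities can occur there.

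\end{document}
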